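\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\title[Closed geodesics and the stability conjecture]{Infinitely many closed geodesics, the stability conjecture, and generic Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every compact manifold of dimension at least two, whatever its fundamental group, a $C^2$-open and dense set of Riemannian metrics carries infinitely many geometrically distinct closed geodesics. We derive this from a dichotomy: a metric is either Anosov or a $C^2$-limit of metrics with a non-hyperbolic closed geodesic. The dichotomy also yields the $C^2$-stability conjecture for geodesic flows in all dimensions. The main tool is a closing lemma for conformal perturbations.
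\end{abstract}
\subjclass[2020]{53C22, 58E10, 37D40, 37C20}
\keywords{closed geodesic, fundamental group, generic metric, closing lemma, structural stability}

\maketitle

\section{Introduction}

This paper concerns the closed geodesics of a generic Riemannian metric when nothing is assumed about the topology of the manifold. Throughout, $M$ is compact, connected, without boundary and of dimension $n\ge2$. All metrics are of class $C^\infty$.

A generic metric has infinitely many geometrically distinct closed geodesics if $\pi_1(M)$ is finite, cf.~\cite{Hi,Ra89,Ra94}. Recent preprints treat all metrics on spheres and three-manifolds \cite{OA} and on simply-connected compact symmetric spaces of rank one \cite{CDZ}. For infinite fundamental groups the known results, generic or not, need topological hypotheses, cf.~\cite{BH,BTZ,SZ,CM2}. Rademacher and Taimanov \cite[Rem.~1]{RT} single out the hardest case: an aspherical manifold in whose fundamental group every element is conjugate to a power of one fixed element. Their methods do not give even a second closed geodesic there.

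We construct closed geodesics from the recurrence of the geodesic flow, without using the topology of the loop space.

\begin{theorem}\label{thm:dich}
If the geodesic flow of $(M,g)$ is not Anosov, then there are smooth functions $\rho$ of arbitrarily small $C^2$-norm such that $e^{2\rho}g$ has a non-hyperbolic closed geodesic.
\end{theorem}

Let $N(t)$ be the number of geometrically distinct closed geodesics of length at most $t$.

\begin{theorem}\label{thm:generic}
On every $M$ there is a $C^2$-open and dense set of Riemannian metrics with the following two properties:

a) the geodesic flow is Anosov, or there is a non-hyperbolic closed geodesic;

b) the geodesic flow has a non-trivial hyperbolic basic set, and hence
$\liminf_{t\to\infty}t^{-1}\log N(t)>0$.
\end{theorem}

Statement b) appears in Contreras \cite{Co}. As explained in \cite[\S1]{CM2}, the proof given there presupposes that a generic metric on $M$ has infinitely many closed geodesics, and this was open for general $M$. A manifold with an Anosov metric is aspherical \cite{Kl}. On all other manifolds, for example on spheres, a) therefore gives a non-hyperbolic closed geodesic. For $S^2$ this is a theorem of Contreras and Oliveira \cite{CO}.

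The geodesic flow of $g$ is \emph{$C^2$-structurally stable} if it is orbit equivalent to the geodesic flow of every metric in a $C^2$-neighborhood of $g$. The next statement is the \emph{stability conjecture} for geodesic flows.

\begin{theorem}\label{thm:stab}
The geodesic flow of $(M,g)$ is $C^2$-structurally stable if and only if it is Anosov.
\end{theorem}

For surfaces, Theorem~\ref{thm:generic}\,a) and Theorem~\ref{thm:stab} are due to Contreras and Mazzucchelli \cite{CM1}, whose proof uses three-dimensional contact topology. Rifford and Ruggiero \cite{RR} treated certain manifolds without conjugate points. For Hamiltonians and Finsler metrics the dichotomy follows from work of Newhouse \cite{Ne}, cf.~\cite{KS}, which rests on the closing lemma of Pugh and Robinson \cite{PR}. That lemma does not apply to Riemannian metrics, because a change of the metric near a point deflects the geodesics in all directions. Rifford's Riemannian closing lemma \cite{Ri} holds in the $C^1$-topology, in which hyperbolicity is not an open condition. Our results rest on the following closing lemma in the $C^2$-topology.

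\begin{theorem}\label{thm:closing}
Let $\Lambda$ be the closure of the set of periodic orbits in the unit tangent bundle $S$ of $(M,g)$. Assume that $\Lambda$ is hyperbolic and $\Lambda\ne S$. Then $\Lambda$ has a neighborhood $U$ with the following property. There are smooth functions $\rho$ of arbitrarily small $C^2$-norm such that $e^{2\rho}g$ has a closed geodesic whose lift to $S$ is not contained in $U$.
\end{theorem}

The proof has three steps. First, volume preservation gives closed $\varepsilon$-pseudo-orbits whose period is smaller than $1/\varepsilon$ by a power of $\varepsilon$. Second, an optimal pseudo-orbit of this kind is so sparse that its errors can be corrected in tubes avoiding all other strands. The exception is a part which is traversed twice in opposite directions. In the third step we treat this part by perturbing a linear boundary value problem.

The tools are collected in Section~\ref{sec:prelim}, and the pseudo-orbits are constructed in Section~\ref{sec:cycles}. Section~\ref{sec:closing} contains the proof of Theorem~\ref{thm:closing}. Theorems~\ref{thm:dich}--\ref{thm:stab} are deduced in Section~\ref{sec:generic}.

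\section{Preliminary facts}\label{sec:prelim}

\subsection{The geodesic flow}
We scale $g$ so that its injectivity radius is at least $100$. The letters $C$ and $c$ denote large and small positive constants. They depend only on $g$ and on the data $U,p,\alpha$ which we attach to $g$ below.

Let $d$ be the Sasaki distance on $S$, let $X$ be the geodesic vector field, and let $\varphi^t$ be its flow. The flow preserves the volume, the bundle $X^\perp$, and the symplectic form $\omega=\langle J\cdot,\cdot\rangle$ on $X^\perp$. The \emph{flip} $v\mapsto-v$ is an isometry which reverses the flow. We have $\varphi^tv\ne-v$ for all $t$ and $v$, since otherwise the flip would fix $\varphi^{t/2}v$. We put
$$
d_\pm(v,v')=\min\{d(v,v'),d(v,-v')\}.
$$

For $v\in S$ let $(t,y)$ be Fermi coordinates along the geodesic $\gamma_v$. The unit vectors near $v$ with foot point in $\{t=0\}$ form a section $\Sigma_v$. By means of $y$ and the conjugate momenta we identify it with a ball around $0$ in $\R^{2n-2}$. Poincar\'e maps between such sections with bounded transit time are symplectic and uniformly bounded in $C^2$. The flip induces a linear isometry $x\mapsto\bar x$ from $\Sigma_v$ to $\Sigma_{-v}=-\Sigma_v$.

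A curve parametrized by $g$-arc length is an unparametrized geodesic of $e^{2\rho}g$ if and only if its curvature vector is the normal part of $\nabla\rho$. The lifts of these curves to $S$ are the orbits of a vector field at $C^1$-distance at most $C\|\rho\|_{C^2}$ from $X$.

\subsection{Hyperbolic sets}
Let $\Lambda$ be as in Theorem~\ref{thm:closing}. There are a compact flip-invariant neighborhood $U\ne S$ of $\Lambda$ and a number $\lambda\in(0,1)$ with the following standard properties, cf.~\cite[\S\S6.4, 18.1]{KH} and \cite{FH}.

\smallskip
(H1) For every neighborhood $V$ of $\Lambda$ there is $\varepsilon>0$ such that every periodic curve $z:\R\to U$ with $d(z(t+s),\varphi^sz(t))\le\varepsilon$ for all $t$ and all $s\in[0,1]$ lies in $V$.

\smallskip
Indeed, $z$ is shadowed by a periodic orbit, and this orbit lies in $\Lambda$.

\smallskip
(H2) Let $v_k,\dots,v_l\in U$, where each $v_{j+1}$ is sufficiently close to some $\varphi^tv_j$ with $t\in[\frac12,3]$. Let $A_j$ be the derivative of the Poincar\'e map $f_j:\Sigma_{v_j}\to\Sigma_{v_{j+1}}$ at a point sufficiently close to $0$. Then the $A_j$ preserve a splitting into two $(n-1)$-dimensional spaces, with projections bounded by $C$. In $i$ steps the first space is contracted forwards, and the second backwards, by the factor $C\lambda^i$.

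\smallskip
In the situation of (H2) the equation $x_{j+1}=A_jx_j+e_j$ has a solution which is linear in $e$ and satisfies $\max|x_j|\le C\max|e_j|$. By the contraction principle, if the $f_j(0)$ are small there is a true orbit
\begin{equation}\label{eq:shadow}
y_{j+1}=f_j(y_j)\quad\mbox{with}\quad\max|y_j|\le C\max|f_j(0)|.
\end{equation}
Moreover, every solution of $x_{j+1}=A_jx_j$ satisfies
\begin{equation}\label{eq:ends}
|x_j|\le C\big(\lambda^{j-k}|x_k|+\lambda^{l-j}|x_l|\big).
\end{equation}

\subsection{Joining two geodesics}
Conformal perturbations which join two geodesics and leave crossing ones undisturbed were used in \cite{Ri}. We need a version with a $C^2$-estimate.

\begin{lemma}\label{lem:join}
There is $c_1>0$ with the following property. Let $I$ be $[\frac15,\frac25]$ or $[\frac35,\frac45]$, let $0<w\le c_1$, and let $Z\subset I$ be a set whose $w$-neighborhood has measure at most $c_1$. Let $d(v,v')\le c_1w$. Then there is a smooth function $\rho$, supported in the tube $\{t\in I\setminus Z,\ |y|\le w\}$ around $\gamma_v$, with
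$$
\|\rho\|_{C^1}\le Cd(v,v'),\qquad\|\rho\|_{C^2}\le Cd(v,v')/w,
$$
such that $\gamma_{v'}$, continued over $I$ as a geodesic of $e^{2\rho}g$, stays in $\{|y|\le w\}$ and afterwards coincides with $\gamma_v$.
\end{lemma}

\begin{proof}
Choose $\chi:\R\to[0,1]$ supported in $I\setminus Z$, equal to $1$ on $I$ outside a set of measure $3c_1$, and with $|\chi^{(i)}|\le Cw^{-i}$ for $i\le2$. Let $\psi$ be supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. For a normal Jacobi field $Y$ along $\gamma_v$ put
$$
\rho=\chi(t)\,\psi(y/w)\,\langle Y(t),y\rangle .
$$
Then $\|\rho\|_{C^1}\le C\|Y\|$ and $\|\rho\|_{C^2}\le C\|Y\|/w$. For $|y|\le w/2$ the geodesic equation for a graph $y(t)$ reads
$$
y''+\mathcal R(t)y=\chi Y+O(\|Y\|^2+|y|^2+|y'|^2),
$$
where $\mathcal R$ is the curvature operator. For the linear equation and any Jacobi field $Y_1$ we have $(\langle y',Y_1\rangle-\langle y,Y_1'\rangle)'=\chi\langle Y,Y_1\rangle$. If $c_1$ is small, then $\int\chi|Y|^2\ge c\|Y\|^2$. So the linear part of the map $Y\mapsto(y(1),y'(1))$ has a uniformly bounded inverse. Brouwer's fixed point theorem gives $Y$ with $\|Y\|\le Cd(v,v')$ and $y(1)=y'(1)=0$. The corresponding solution satisfies $|y|\le Cd(v,v')\le w/2$.
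\end{proof}

\begin{lemma}\label{lem:cross}
Let $\Gamma,\Gamma'$ be geodesic segments of length at most $3$ whose lifts to $S$ have $d_\pm$-distance $\theta>0$. The set of times at which $\Gamma$ is within distance $w$ of $\Gamma'$ in $M$ has diameter at most $Cw/\theta$.
\end{lemma}

\begin{proof}
Let $t<t'$ be two such times. We may assume $t'-t\ge10w$. Moving the end points of $\Gamma|_{[t,t']}$ by $w$ changes its initial vector by at most $Cw/(t'-t)$. Hence $\theta\le Cw/(t'-t)$.
\end{proof}

\subsection{A symplectic boundary value problem}
The next lemma is proved by maximizing a determinant, as in the classical construction of Fekete points and Auerbach bases.

\begin{lemma}\label{lem:green}
Let $A_a,\dots,A_{b-1}$ be symplectic matrices, let $\mathcal L,\mathcal L'$ be Lagrangian subspaces, let $\mathcal A\subset\{a,\dots,b\}$ contain $a$ and $b$, and let $0<\delta<1$. There are symplectic matrices $B_k$ with $\|B_k-1\|\le\delta$, and $B_k=1$ for $k\notin\mathcal A$, with the following property. For all vectors $e_k$ with $e_k=0$ for $k\notin\mathcal A$, the system
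$$
x_a\in\mathcal L,\qquad x_k^+=B_kx_k+e_k,\qquad x_{k+1}=A_kx_k^+,\qquad x_b^+\in\mathcal L'
$$
has a unique solution, and $|x_k|+|x_k^+|\le C\delta^{-1}\sum_l|e_l|$ for $k\in\mathcal A$. Here $C$ depends only on the dimension.
\end{lemma}

\begin{proof}
For $k\in\mathcal A$ let $B_k$ be a product of transvections $x\mapsto x+s\,\omega(\mathbf b,x)\mathbf b$, one for each vector $\mathbf b$ of the standard basis. We number all these steps by $i$, with data $s_i,\mathbf b_i$, and treat the intermediate values of $x$ as further unknowns. The determinant $\Delta(s)$ of the resulting square system is affine in each $s_i$.

It is not identically zero. Let $\mathcal L''$ be the preimage of $\mathcal L'$ under $A_{b-1}\cdots A_a$. If $\omega(\mathbf b,\cdot)$ does not vanish on $\mathcal L\cap\mathcal L''$, then applying a non-trivial transvection along $\mathbf b$ to $\mathcal L$ replaces this intersection by the kernel of $\omega(\mathbf b,\cdot)$ in it. So a suitable $B_a$ makes $\mathcal L$ transverse to $\mathcal L''$.

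Choose $s_i\in\{\pm c\delta\}$ so that $|\Delta(s)|$ is maximal. Then $\Delta(s)\ne0$. Let $x^{(j)}$ be the solution whose only inhomogeneous term is $\mathbf b_j$, added at step $j$. Let $G_{ij}$ be the value of $\omega(\mathbf b_i,x^{(j)})$ at step $i$. The number $\omega(x^{(i)},x^{(j)})$ vanishes at both ends. It changes only by $G_{ij}$ at step $i$ and by $-G_{ji}$ at step $j$. Hence $G_{ij}=G_{ji}$.

Adding $t_i$ to $s_i$ multiplies $\Delta$ by $\det(1-\mathrm{diag}(t_i)G)$. If we change one or two signs, maximality gives
$$
|1+2s_iG_{ii}|\le1,\qquad|(1+2s_iG_{ii})(1+2s_jG_{jj})-4s_is_jG_{ij}^2|\le1 .
$$
Thus $|G_{ij}|\le C/\delta$ for all $i,j$. The partial products in each $B_k$ are close to the identity. So the vectors $\mathbf b_i$ belonging to $B_k$, transported to its beginning or its end, form bases close to the standard one. The estimate follows.
\end{proof}

\section{Short closed pseudo-orbits}\label{sec:cycles}

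\subsection{Volume-preserving maps}
An \emph{$\varepsilon$-chain} of a map $f$ is a sequence $x_0,\dots,x_k$ with $d(f(x_i),x_{i+1})<\varepsilon$. It has $k$ steps, and it is \emph{closed} if $k\ge1$ and $x_k=x_0$. The following proof uses the region growing technique from graph theory, cf.~\cite{LR,Se}.

\begin{proposition}\label{pro:chain}
Let $f$ be a volume-preserving homeomorphism of a closed Riemannian manifold $S$ of dimension $N$, and let $O\subset S$ have positive volume. There is $\gamma\in(0,1)$ such that, for arbitrarily small $\varepsilon$, some closed $\varepsilon$-chain with at most $\varepsilon^{\gamma-1}$ steps meets $O$.
\end{proposition}

\begin{proof}
Let $m$ be the normalized volume. Put $\kappa=m(O)/2$ and $D=\lceil8/\kappa\rceil$. Let $[A,B]_t$ be the probability that a random unit vector $\xi\in TS$ has its foot point in $A$ and $\exp(t\xi)\in B$. This is symmetric and additive in $A$ and $B$, and it is at most $m(A)$. Define
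$$
\ell(A)=m(fA\setminus A)=m(A\setminus fA),\qquad
P_\varepsilon(A)=\frac1\varepsilon\int_0^1[A,S\setminus A]_{\varepsilon s}\,ds .
$$
Since $[A,S\setminus A]_t$ is subadditive in $t$, we have $P_{i\varepsilon}\le P_\varepsilon$ for integers $i\ge1$. For small $r$ and a fixed foot point, the proportion of pairs $(s,\xi)$ with $\exp(rs\xi)\in A$ is at most $\frac14+Cm(A)r^{-N}$. Therefore
\begin{equation}\label{eq:iso}
P_r(A)\ge\frac{m(A)}{2r}\qquad\mbox{if $r$ is small and $r\ge Cm(A)^{1/N}$.}
\end{equation}

\emph{Splitting a set.} Let $\varepsilon$ be small, $0<q\le1$, and $L=\lceil2(N+2)q^{-1}\log(1/\varepsilon)\rceil$. Assume that no closed $2\varepsilon$-chain with at most $2L$ steps meets $O$. Let $G$ satisfy
$$
m(G)\ge\varepsilon,\qquad m(G\cap O)\ge\kappa\,m(G),\qquad\ell(G)\le q\,m(G).
$$
We claim that $G$ is a disjoint union $G^1\cup G^2$ with
\begin{equation}\label{eq:split}
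\begin{gathered}
m(G^i)\ge\tfrac\kappa4m(G),\qquad\ell(G^i)\le Dq\,m(G^i),\\
P_\varepsilon(G^1)+P_\varepsilon(G^2)\le P_\varepsilon(G)+6q\,m(G)/\varepsilon .
\end{gathered}
\end{equation}

We remove pieces from $G$ as long as the remainder $G'$ has measure greater than $(1-\kappa/2)m(G)$. Choose $Q\subset G'\cap O$ of diameter less than $\varepsilon$ and measure $\varepsilon^{N+2}$. Let $F_i^+$ be the set of end points of $\varepsilon$-chains in $G'$ which start in $Q$ and have at most $i$ steps. Let $F_i^-$ be the set of initial points of such chains which end in $Q$. By assumption $F_L^+\cap F_L^-=Q$. By the choice of $L$ there is, for each sign, an $i<L$ with
$$
m(F^\pm_{i+1}\setminus F^\pm_i)\le q\,m(F_i^\pm).
$$
We remove the smaller of these two sets $F_i^\pm$. What remains has measure at least $(m(G')-m(Q))/2\ge m(G)/4$.

When the process stops, let $A^\pm$ be the union of the removed pieces of sign $\pm$. Consider a step $x\to y$ of a chain with $x$ in a removed piece $F_i^+$ and $y\in G\setminus A^+$. Either $y\in F^+_{i+1}\setminus F^+_i$, or $y$ lies in a piece $F^-_j$ removed earlier and $x\in F^-_{j+1}\setminus F^-_j$. Hence $[fA^+,G\setminus A^+]_t\le q\,m(G)$ for $0\le t<\varepsilon$. In the same way $[f(G\setminus A^-),A^-]_t\le q\,m(G)$.

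One of the sets $A^\pm$ has measure at least $\kappa m(G)/4$. So we obtain a partition with $m(G^i)\ge\kappa m(G)/4$ and $[fG^1,G^2]_t\le q\,m(G)$. The case $t=0$ gives $\ell(G^i)\le2q\,m(G)$, and then $[G^1,G^2]_t\le3q\,m(G)$. This proves \eqref{eq:split}.

\emph{Iteration.} Suppose that the proposition fails for a small $\gamma>0$. For small $\varepsilon_0$ let $k$ be maximal with $D^k\le\varepsilon_0^{-1/2}$, and put
$$
\Pi=\varepsilon_0^{-2\gamma},\qquad\varepsilon_j=D^j\varepsilon_0,\qquad q_j=\Pi\varepsilon_j\qquad(0\le j\le k).
$$
For the pair $(\varepsilon_j,q_j)$ we have $2L\le(2\varepsilon_j)^{\gamma-1}$, so the assumption on chains holds. Start with $G_0=S$. Split $G_j$ by \eqref{eq:split}, and take one of the two parts as $G_{j+1}$. By averaging, and since $P_{\varepsilon_{j+1}}\le P_{\varepsilon_j}$, we can choose it so that for all $j$
$$
m(G_j\cap O)-\frac{\kappa}{6k\Pi}P_{\varepsilon_j}(G_j)\ge\Big(2-\frac jk\Big)\kappa\,m(G_j).
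$$
Also $\ell(G_j)\le q_jm(G_j)$ and $m(G_j)\ge D^{-j}\ge\varepsilon_j$, so the induction continues.

At the end $P_{\varepsilon_k}(G_k)\le6k\Pi\,m(G_k)/\kappa$ and $m(G_k)\le(1-\kappa/4)^k\le\varepsilon_0^{b}$, where $b\in(0,\frac14)$ depends only on $\kappa$. Apply \eqref{eq:iso} with a multiple $r$ of $\varepsilon_k$ of the order $\varepsilon_0^{b/N}$. We get $\varepsilon_0^{-b/N}=O(\varepsilon_0^{-2\gamma}\log(1/\varepsilon_0))$, which is false if $2\gamma<b/N$.
\end{proof}

\subsection{Minimal cycles}
From here to the end of Section~\ref{sec:closing} we assume the hypotheses of Theorem~\ref{thm:closing}. Let $\gamma$ be given by Proposition~\ref{pro:chain} for $f=\varphi^1$ and $O=S\setminus U$. Fix $p\ge4$ and $\alpha>1$ with $(1-\gamma)(\alpha+1/p)<1$, and put $\beta=1/\alpha<1$.

A \emph{cycle} is a $W^{1,p}$-map $z:\R/T\Z\to S$ with $T\ge1$. Its \emph{defect} is $u=z'-X(z)$, and its \emph{cost} is $E=\|u\|_{L^p}$. It is \emph{essential} if it is not contained in the interior of $U$. By (H1), a cycle which meets a given compact subset of $S\setminus\Lambda$ is essential as soon as its cost is small enough.

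The chains of Proposition~\ref{pro:chain} give essential cycles with $T\le\varepsilon^{\gamma-1}$ and $E\le C\varepsilon T^{1/p}$. For these $T^\alpha E\to0$. For each integer $\nu\ge1$ we choose a \emph{minimal cycle}, that is, a minimizer of $T^\alpha E$ among the essential cycles of period at most $\nu$. It exists by weak compactness. From now on $T$ and $E$ denote its period and cost, and all limits refer to $\nu\to\infty$. No periodic orbit is essential, so $E>0$ and
\begin{equation}\label{eq:limit}
T\to\infty,\qquad T^\alpha E\to0 .
\end{equation}
An essential cycle of period $T'\le T$ has cost
\begin{equation}\label{eq:minimal}
E'\ge(T/T')^\alpha E .
\end{equation}
A cycle of period $T$ and cost at most $1.1E$ is called \emph{almost minimal}. Distances between times are measured in $\R/T\Z$.

We exploit \eqref{eq:minimal} by taking shortcuts, a device familiar from \cite{Ha,BQ}.

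\begin{lemma}\label{lem:sparse}
There are constants $C,c_0>0$ such that for every compact flip-invariant set $K\subset S\setminus\Lambda$, all large $\nu$ and all almost minimal cycles $z$ the following holds.

a) Let $v\in K$ and $\theta\ge E$. There are at most $C(\theta/E)^\beta$ times $t$, mutually at least $1$ apart, with $d_\pm(z(t),v)\le\theta$.

b) If $z(t)\in K$ and $|t-t'|\ge\frac1{10}$, then $d(z(t),z(t'))>c_0E$.

c) Call $(s,t)$ a \emph{chord} if $d(z(t),-z(s))\le c_0E$ and one of $z(s),z(t)$ lies in $K$. There are no three chords with
$$
s_1<t_1\le s_2<t_2\le s_3<t_3\le s_1+T .
$$
There are no two chords $(s,t)$, $(s',t')$ with $s\le s'\le t\le t'\le s+T$ and $1\le(s'-s)+(t'-t)\le T-1$.
\end{lemma}

\begin{proof}
Suppose that one or two arcs of $z$, possibly flipped and reversed, have total length at least $1$ and close up with gaps of size at most $\theta$. A gap is removed by applying, during the preceding half unit of time, the flow of a vector field of $C^1$-norm at most $C\theta$, with flow time growing from $0$ to $1$. We obtain a cycle of cost at most $(1+C\theta)E_0+C\theta$, where $E_0$ is the $L^p$-norm of the defect of the arcs. The cycles formed below pass near $K$. They are therefore essential if $\theta$ is below some $\theta_K>0$ and $\nu$ is large.

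a) Suppose that $z$ makes $i$ such visits to the $\theta$-ball around $v$, or to that around $-v$. The shortest arc between two of them has length at most $T/i$. For $\theta\le\theta_K$, \eqref{eq:minimal} gives $i^\alpha E\le1.2E+C\theta$. For $\theta>\theta_K$ we use $i\le T\le(\theta_K/E)^\beta$, which follows from \eqref{eq:limit}.

b) For $|t-t'|\le1$ this is clear. Otherwise apply the inequality just obtained with $i=2$ and $\theta=c_0E$.

c) Given three chords, follow $[s_i,t_{i+1}]$ by the reverse of $[t_i,s_{i+1}]$, with cyclic indices. The periods of these three cycles add up to $2T$. For small $c_0$ each cost is less than $\frac32E$, because $1.1\cdot2^{1/p}<1.4$. This contradicts \eqref{eq:minimal}. Given two chords, follow $[s,s']$ by the reverse of $[t,t']$, and $[s',t]$ by the reverse of $[t',s+T]$. These periods add up to $T$, and we get a contradiction again.
\end{proof}

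We shall use Gronwall's inequality in the form
\begin{equation}\label{eq:gronwall}
d\big(z(t+s),\pm z(t'\pm s)\big)\le Ce^{C|s|}\big(d(z(t),\pm z(t'))+\sup|u|\big),
\end{equation}
where the supremum is taken over the two arcs.

\subsection{Isolating the large defects}
Lemma~\ref{lem:sparse} separates the strands only by $c_0E$, while the defect may also be of order $E$. The next lemma creates more room at the places where this happens.

\begin{lemma}\label{lem:slide}
Let $0<\sigma<1<R$. Along a subsequence there are almost minimal cycles $z$ of class $C^1$ with $|u|\le CE$, and a compact set $K_0\subset S\setminus\Lambda$, such that $|u(t)|>\sigma E$ implies
$$
z(t)\in K_0\qquad\mbox{and}\qquad d_\pm(z(t),z(t'))\ge RE\quad\mbox{for }|t-t'|\ge\tfrac1{10}.
$$
\end{lemma}

\begin{proof}
Let $z$ be the minimal cycle. Nearby cycles are essential by (H1), so $z$ satisfies the Euler--Lagrange equation. For $\xi=|u/E|^{p-2}u/E$ it reads $\nabla_t\xi=-(\nabla X)^*\xi$. Hence $|u|$ varies by a bounded factor on unit intervals. Since $\int|u/E|^p=1$, we get $|u|\le CE$, and the set $\{|u|\ge\sigma E/2\}$ is covered by boundedly many unit intervals.

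We pass to a subsequence such that this set lies in $\bigcup_{i=1}^l[t_i-D,t_i+D]$, where $l$ and $D$ are fixed, $|u(t_i)|\ge\sigma E/2$, and $|t_i-t_j|\to\infty$ for $i\ne j$. We may assume that $z(t_i)\to v_i$ and that $\xi(t_i+\cdot)\to\xi_i\ne0$ locally uniformly. The field $\xi_i$ solves the adjoint linearized equation along the orbit of $v_i$. It lies in $L^{p/(p-1)}(\R)$, so it tends to zero in both time directions. The constant $\langle\xi_i,X\rangle$ therefore vanishes. Since the flow is symplectic on $X^\perp$, the field $Y_i=J\xi_i$ solves the linearized equation. It is bounded and orthogonal to $X$, so $v_i\notin\Lambda$. Let $K_0\subset S\setminus\Lambda$ be a compact neighborhood of the arcs $\varphi^{[-D,D]}v_i$.

Fix a large number $H$. Choose compactly supported cutoff functions $\chi_i$, equal to $1$ on $[-D,D]$, such that $H\chi_i'Y_i$ has $L^\infty$- and $L^p$-norm less than $\sigma/(20l)$. Extend $\chi_i(t)Y_i(t)$ to a smooth time-dependent vector field on $S$ which vanishes for $t\notin\mathrm{supp}\,\chi_i$. For $\mu\in[0,H]^l$ define $z_\mu(t_i+t)$ by moving $z(t_i+t)$ along this field for the time $\mu_iE$. The defect changes by $E(\mu_i\chi_i'Y_i+o(1))$, and only on intervals of bounded length. So all the cycles $z_\mu$ are almost minimal. Their defect is at most $CE$ everywhere, and at most $\sigma E$ outside the intervals $[t_i-D,t_i+D]$.

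Suppose that the asserted inequality fails for $z_\mu$ at a time in the $i$-th interval. By \eqref{eq:gronwall} there is $t'$ with $|t'-t_i|\ge\frac1{10}$ and
$$
d_\pm(z_\mu(t_i),z_\mu(t'))\le C'E .
$$
Here and below $C'$ is independent of $H$ and $\nu$. The orbit of $v_i$ is not periodic and does not contain $-v_i$. Hence $t'-t_i\notin\mathrm{supp}\,\chi_i$ for large $\nu$, and $z_\mu(t')$ does not depend on $\mu_i$.

Fix the other parameters. By Lemma~\ref{lem:sparse}\,a), applied with $\mu_i=0$, the possible times $t'$ lie in $C'H^\beta$ intervals of length $2$. On each of them the cycle is within $CE$ of an orbit segment. As $\mu_i$ varies, $z_\mu(t_i)$ moves with velocity $E(Y_i(0)+o(1))$, which is transverse to the flow. So each interval excludes a set of $\mu_i$ of measure at most $C'$. The excluded parameters thus have relative measure at most $C'H^{\beta-1}$ in $[0,H]^l$. For large $H$ some $\mu$ remains.
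\end{proof}

\section{The closing lemma}\label{sec:closing}

\subsection{The choice of constants}
Fix a small $\delta>0$. We shall construct $\rho$ with $\|\rho\|_{C^2}\le C\delta$. Put $\eta=\delta^6$, and choose $R$ and an integer $W\ge10$ with
$$
R^{\beta-1}\le\delta^2,\qquad(1-\delta)^W\le\eta,\qquad\lambda^W\le\eta .
$$
Constants written $C_W$ may depend on $\delta$ and $W$, but not on later choices. Let $r_1$ be a small fixed multiple of $E$ and $r_2=\delta^3r_1$. We choose first $r_1/E$ and then $\sigma$ so small that
$$
C_Wr_1\le\delta^2E,\qquad C_W\sigma E\le\delta^2r_2
$$
for the finitely many constants $C_W$ which occur below.

Let $z$ and $K_0$ be given by Lemma~\ref{lem:slide}. Choose a flip-invariant open neighborhood $V$ of $\Lambda$ such that $\varphi^t\overline V\subset\mathrm{int}\,U\setminus K_0$ for $|t|\le W+30$. We use Lemma~\ref{lem:sparse} for a set $K$ whose interior contains $\varphi^t(S\setminus V)$ for these $t$. Finally $\nu$ is taken large.

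\subsection{Turns}
Put $\tau_k=kT/\lfloor T\rfloor$, $z_k=z(\tau_k)$ and $\Sigma_k=\Sigma_{z_k}$. The \emph{vertex} $k$ is \emph{active} if $z_k\notin V$, and \emph{passive} otherwise. Active vertices exist because $z$ is essential. Lemma~\ref{lem:sparse} gives no information near $\Lambda$, so we shall correct errors only at active vertices.

An \emph{$r$-turn} is an interval $[s,t]$ with $s<t<s+T$ such that $d(z(t),-z(s))\le r$ and $z(s),z(t)$ are not both in $V$. For $r\le E$ the lengths of the $r$-turns tend to infinity with $\nu$, since no orbit joins a vector to its flip.

\smallskip
\emph{Case I: there is no $r_2$-turn.} We keep the whole cycle and put $r=r_2$.

\smallskip
\emph{Case II: there is an $r_2$-turn $[s,t]$.} Then $[t,s+T]$ is one as well. We take a shortest $r$-turn $[s_1,t_1]\subset[s,t]$, the \emph{left turn}, and a shortest $r$-turn $[s_2,t_2]\subset[t,s+T]$, the \emph{right turn}. Each has its own \emph{level} $r\in\{r_1,r_2\}$, specified below. The closed geodesic will follow $z$ from $s_1$ to $t_2$ and return alongside the arc $[t_1,s_2]$.

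Let $a$ be the last vertex with $\tau_a\le t_1$, and $b$ the first vertex with $\tau_b\ge s_2$. We declare $a$ and $b$ to be active. Put
$$
s_*=s_1+t_1-\tau_{a-W},\qquad t_*=s_2+t_2-\tau_{b+W}.
$$
Let $a'$ be the first vertex with $\tau_{a'}\ge s_*+1$, and $b'$ the last vertex with $\tau_{b'}\le t_*-1$. We keep only the arc $[s_*,t_*]$ and the vertices $a',\dots,b'$. The vertices $k$ with $a-W\le k<b+W$ are called \emph{doubled}.

The left turn is \emph{exposed} if $a-W,\dots,a-1$ and $a'$ are active. Otherwise it is \emph{hidden}, and then the points $z_{a-W},\dots,z_a,z_{a'}$ lie in $U$. For the right turn we use $b+1,\dots,b+W$ and $b'$ in the same way.

If both turns are hidden at level $r_1$, we take this level for both. Otherwise we take the level $r_1$ for a turn which is exposed at that level, and $r_2$ for the other turn. Put $\hat r=r$ for an exposed turn and $\hat r=r/\eta$ for a hidden one. In every case
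\begin{equation}\label{eq:levels}
\mbox{the two numbers $\hat r$ differ by a factor of at most $\delta^{-3}$.}
\end{equation}

As long as two strands are closer than $RE$, their defects are at most $\sigma E$. So \eqref{eq:gronwall} gives, for $|t-t_1|\le W+20$,
\begin{equation}\label{eq:tight}
d\big(z(t),-z(s_1+t_1-t)\big)\le C_Wr,\qquad|u(t)|,\ |u(s_1+t_1-t)|\le\sigma E .
\end{equation}
The same holds for the right turn.

\subsection{The distance between the strands}
Let $I_k=[\tau_k,\tau_{k+1}]$. In Case II we use the indices $a'-1\le k\le b'$ and put $I_{a'-1}=[s_*,\tau_{a'}]$ and $I_{b'}=[\tau_{b'},t_*]$ instead. The index $a'-1$ does not count as active in the statements below.

Call $k$ a \emph{peak} if $|u|>\sigma E$ somewhere on $[\tau_k-2,\tau_k+2]$. Define
$$
(\theta_k,w_k)=\begin{cases}
(RE,\ E/\delta)&\mbox{if $k$ is a peak,}\\
(E,\ \delta E)&\mbox{if $k$ is doubled and not a peak,}\\
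(r,\ \delta r)&\mbox{otherwise.}
\end{cases}
$$
In Case II, $r$ is the level of the turn containing $I_k$.

\begin{lemma}\label{lem:sep}
Let $k$ be active, $l\ne k$, $t\in\tau_k+[\frac15,\frac45]$ and $t'\in I_l$. Then
$d_\pm(z(t),z(t'))\ge c\max\{\theta_k,\theta_l\}$.
\end{lemma}

\begin{proof}
If $k$ or $l$ is a peak, this follows from Lemma~\ref{lem:slide} and \eqref{eq:gronwall}. Assume that neither is. By Lemma~\ref{lem:sparse}\,b) we need only consider $\theta=d(z(t),-z(t'))$, and we may assume $\theta\le c_0E/2$.

In Case II we first show that $t$ and $t'$ lie in the same turn and that $k,l$ are not doubled. Let $t_-<t_+$ be the two times in increasing order. They form a chord in $[s_1+1,t_2-1]$. Lemma~\ref{lem:sparse}\,c) excludes each of the arrangements
$$
t_-\le t_1<t_+,\qquad t_-<s_2\le t_+,\qquad t_1<t_-<t_+<s_2 .
$$
So both times lie in one turn, say the left one. Suppose that $t_+\ge\tau_{a-W}$. By \eqref{eq:tight}, $z(t_-)$ is within $c_0E$ of $z(s_1+t_1-t_+)$, and $s_1+t_1-t_+\le s_*\le t_-$. Lemma~\ref{lem:sparse}\,b) forces $t_--s_*<\frac1{10}$ and $t_+-\tau_{a-W}<\frac1{10}$. Then neither time can be $t$. Hence $t_+<\tau_{a-W}$.

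In both cases \eqref{eq:gronwall} gives $d(z_k,-z(t'+t-\tau_k))\le C(\theta+\sigma E)$, and $z_k\notin V$. This distance exceeds $r$, since otherwise we would have an $r_2$-turn in Case I, or a shorter $r$-turn in Case II. So $\theta\ge cr$.
\end{proof}

\subsection{A closed broken geodesic}
A \emph{broken geodesic} consists of orbit segments joining successive sections. In each section it has an arrival point and a departure point, and their difference is its \emph{jump}.

\begin{proposition}\label{pro:broken}
There is a broken geodesic with segments $\Gamma_k$, the \emph{main strand}, with the following properties.

a) The lift of $\Gamma_k$ is within $C\delta^2\theta_k$ of $z|_{I_k}$. The jump at $k$ is zero if $k$ is passive, and at most $C\delta w_k$ if $k$ is active.

b) In Case I the main strand is closed. In Case II it runs from $-\Sigma_{a-W}$ to $-\Sigma_{b+W}$, and it is closed up, without further jumps, by the reverse of a \emph{second strand} running from $\Sigma_{a-W}$ to $\Sigma_{b+W}$.

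c) The second strand stays within $C\delta^2E$ of the main strand and jumps only at active doubled vertices. If it arrives at such a vertex with offset $\xi$ from the main strand, then it departs with an offset $\xi^+$ satisfying $|\xi^+-\xi|\le\delta|\xi|$.
\end{proposition}

\begin{proof}
Let $f_k:\Sigma_k\to\Sigma_{k+1}$ be the Poincar\'e maps along the whole cycle. Along a maximal run of passive vertices, including the two adjacent active ones, $z$ lies in $U$ and $|u|\le\sigma E$. By \eqref{eq:shadow} there are departure points $y_k$ with $|y_k|\le C\sigma E$ which equal the arrival points $y_k^-=f_{k-1}(y_{k-1})$ at all passive vertices. The jumps are at most $CE$ at peaks and $C\sigma E$ elsewhere. Since $R\ge\delta^{-2}$, this settles Case I.

\smallskip
\emph{The equations in Case II.} Let $a''$ be the first active vertex with $a''\ge a'$, and $b''$ the last active vertex with $b''\le b'$. Then $a''\le a$ and $b''\ge b$. We keep the segments between $a''$ and $b''$. The reverse of the rest of the closed curve will pass through the sections
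\begin{equation}\label{eq:sections}
-\Sigma_{a''},\dots,-\Sigma_{a'},\qquad\Sigma_{a-W},\dots,\Sigma_{b+W},\qquad-\Sigma_{b'},\dots,-\Sigma_{b''}.
\end{equation}
We number them $j_0,\dots,j_1$, extending the numbering of the middle block. As reference points we use the flips of the $y_k^-$ in the first block and the flips of the $y_k$ in the last block. Each of these two families lies on a true orbit. In the middle block we use $y_j^-$ for arrival and $y_j$ for departure, except that at $b+W$ we use $y^-_{b+W}$ for both.

Let the curve arrive with offset $x_j$ from the reference point and depart with offset $B_jx_j$. Here $B_j$ is a symplectic matrix with $\|B_j-1\|\le\delta$, and $B_j=1$ except at active doubled vertices. We have to solve
\begin{equation}\label{eq:rec}
x_{j+1}=A_jB_jx_j+h_j+O(|x_j|^2),
\end{equation}
where $A_j$ is the derivative of the Poincar\'e map at the reference point. The terms $h_j$ vanish except at the two transitions between the blocks, where $|h_j|\le C_Wr$ by \eqref{eq:tight}. There is no boundary condition, since $x_{j_0}$ and $x_{j_1}$ only change the jumps of the main strand at $a''$ and $b''$.

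If $a''$ or $b''$ is doubled, then c) requires that the second strand copy this change. We then replace the departure offset at that vertex by $B_j(x_j-\bar x_{j_0})$ or $B_jx_j+\bar x_{j_1}$, respectively, making both changes if $a''=b''$. Up to quadratic terms this adds a linear term $Qx$ to \eqref{eq:rec}, supported at $a''$ or $b''$.

\smallskip
\emph{The choice of the $B_j$.} Propagate $h_{a-W-1}$ forwards to the index $a$ by the matrices $A_j$. The result has norm at most $Cr$. Indeed, by \eqref{eq:tight} the true orbit through the reference point in $-\Sigma_{a'}$ meets $\Sigma_a$ within $Cr+C_W\sigma E$ of $z_a$, and the error of the linearization is at most $C_W(\sigma E+r^2)$.

If the left turn is hidden, we put $B_j=1$ for $j<a$. If it is exposed, we choose $B_{a-W},\dots,B_{a-1}$ so that each multiplies the propagated vector by $(1+\delta)^{-1}$. This is possible by scaling the vector and its image under $J$ by reciprocal factors. Doubling $W$ at the outset, we may assume $(1+\delta)^{-W}\le\eta$. In both cases the propagated vector has norm at most $C\eta\hat r$ at the index $a$.

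Let $\Phi$ be the product of the $A_jB_j$ for $j_0\le j<a$. The singular value decomposition of the symplectic matrix $\Phi$ gives a Lagrangian subspace $\mathcal L$, spanned by the images of $n-1$ most expanded directions, with $\|\Phi^{-1}|_{\mathcal L}\|\le1$. For a hidden turn (H2) improves this bound to $C\lambda^{a-j_0}$. By \eqref{eq:ends}, a homogeneous solution on $[j_0,a]$ with $x_a\in\mathcal L$ satisfies
\begin{equation}\label{eq:back}
|x_{j_0}|\le|x_a|\ \mbox{ if exposed},\qquad|x_j|\le C\lambda^{a-j}|x_a|\ \mbox{ if hidden}.
\end{equation}
In the exposed case $j_0$ is the only index of the first block.

We treat the right turn in the same way with time reversed. This defines $B_j$ for $j>b$ and a Lagrangian subspace $\mathcal L'$ of departure offsets at $b$. Finally we choose $B_a,\dots,B_b$ by Lemma~\ref{lem:green}, with $\mathcal A$ the set of active vertices.

\smallskip
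\emph{The linear equation.} Consider $x_{j+1}=A_jB_jx_j+e_j$. We first move all inhomogeneous terms to active vertices in $[a,b]$. For terms inside an outer block or a passive run in $[a,b]$ we solve the equation on that stretch by (H2), which leaves terms only at its ends. Terms between the first block and $a$ are propagated forwards to $a$. Terms between $b$ and the last block are propagated backwards to $b$. Then we apply Lemma~\ref{lem:green} and continue its solution homogeneously beyond $a$ and $b$. At passive vertices it is estimated by \eqref{eq:ends}. This defines a linear solution operator $\mathcal G$ with
$$
\max_j|(\mathcal Ge)_j|\le C_W\|e\|_1,\qquad\|e\|_1=\sum_j|e_j| .
$$

Put $x^0=\mathcal Gh$. Here Lemma~\ref{lem:green} is applied to two terms of size $C\eta\hat r$. By \eqref{eq:levels} its solution has norm at most $C\delta^{-1}\eta\,\delta^{-3}\hat r=C\delta^2\hat r$ at either end, where $\hat r$ belongs to that end. With \eqref{eq:back} we obtain
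\begin{equation}\label{eq:size}
|x_j^0|\le C\delta^2r\ \mbox{ on the outer blocks},\qquad|x^0_j|\le C_Wr_1\le\delta^2E\ \mbox{ everywhere}.
\end{equation}

\smallskip
\emph{The nonlinear equation.} We look for $x=x^0+\mathcal Ge$ with $e=Qx+\mathcal N(x)$, where $\mathcal N$ collects the quadratic terms. There are at most $3T$ indices. So \eqref{eq:limit} gives $\|\mathcal N(x)\|_1\le C_WTE^2=o(E)$ for $\|e\|_1\le E$.

If $a''$ is doubled, then the left turn is hidden and $a-j_0\to\infty$. By \eqref{eq:back}, $|(\mathcal Ge)_{j_0}|=o(1)\|e\|_1$ whenever $e_j=0$ for $j<a-W-1$. The same holds on the right. Hence $\|Qx^0\|_1=o(E)$ and $\|(Q\mathcal G)^2\|=o(1)$, and $1-Q\mathcal G$ has an inverse of norm at most $C_W$. Brouwer's theorem gives a solution of
$$
e=(1-Q\mathcal G)^{-1}\big(Qx^0+\mathcal N(x^0+\mathcal Ge)\big)
$$
with $\|e\|_1=o(E)$. So $x$ satisfies \eqref{eq:size} as well, up to a factor $2$.

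The part of the solution in the middle block of \eqref{eq:sections} is the second strand. The reverses of the other parts, including the two transitions, extend the segments between $a''$ and $b''$ to the main strand. Properties a)--c) follow from \eqref{eq:size} and the construction.
\end{proof}

\subsection{The conformal factor}

\begin{proof}[Proof of Theorem~\ref{thm:closing} in the Introduction]
Let $k$ be active and $l\ne k$. Let $\theta_{kl}$ be the $d_\pm$-distance between the lifts of $\Gamma_k|_{[1/5,4/5]}$ and $\Gamma_l$. Lemma~\ref{lem:sep} and Proposition~\ref{pro:broken}\,a) give $\theta_{kl}\ge c\max\{\theta_k,\theta_l\}$. By Lemma~\ref{lem:sparse}\,a), for $\theta\ge E$ at most $C(\theta/E)^\beta$ indices $l$ satisfy $\theta_{kl}\le\theta$. We sum over dyadic ranges of $\theta_{kl}$ and use $\beta<1$:
\begin{equation}\label{eq:sum}
\sum_{l\ne k}\frac{w_k+w_l}{\theta_{kl}}
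\le C\delta\sum_{l\ne k}\min\Big\{1,\frac E{\theta_{kl}}\Big\}+\frac2\delta\sum_{\theta_{kl}\ge cRE}\frac E{\theta_{kl}}
\le C\delta+\frac{CR^{\beta-1}}\delta\le C\delta .
\end{equation}
The second sum accounts for the pairs which contain a peak.

Let $Z_k$ be the set of $t\in[\frac15,\frac45]$ for which $\Gamma_k(t)$ is within $4(w_k+w_l)$ of $\Gamma_l$ for some $l\ne k$. By Lemma~\ref{lem:cross} and \eqref{eq:sum}, the $2w_k$-neighborhood of $Z_k$ has measure at most $C\delta$. We apply Lemma~\ref{lem:join} along $\Gamma_k$ with $I=[\frac15,\frac25]$, $w=w_k$ and $Z=Z_k\cap I$. It gives a function $\rho_k$ with $\|\rho_k\|_{C^2}\le C\delta$ which removes the jump of the main strand at $k$.

Suppose that $k$ is also doubled, and let $\xi,\xi^+$ be as in Proposition~\ref{pro:broken}\,c). Compose the Poincar\'e map of $e^{2\rho_k}g$ over $[0,\frac12]$ with the inverse of that of $g$. This map takes the arrival point of the main strand to its departure point, and its derivative is $C\delta$-close to the identity. So the second strand continues as if it had departed with the offset $\xi+O(\delta|\xi|)=\xi^++O(\delta|\xi|)$.

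If $\xi\ne0$, we remove the remaining error by Lemma~\ref{lem:join}, applied along the second strand with $I=[\frac35,\frac45]$ and $w=c_2|\xi|$. Here $c_2$ is small and independent of $\delta$. We exclude the $w_k$-neighborhood of $Z_k$ and the times at which the second strand is within $2w$ of $\Gamma_k$. By Lemma~\ref{lem:cross} the latter times lie in an interval of length $Cc_2$, so the lemma applies. We obtain a function $\rho_k'$ with $\|\rho'_k\|_{C^2}\le C\delta$ whose support misses $\Gamma_k$.

All curves and supports with index $l$ lie in the $2w_l$-neighborhood of $\Gamma_l$. By the definition of $Z_k$, the supports of $\rho_k$ and $\rho_k'$ miss this neighborhood for $l\ne k$. Hence all supports are disjoint, and no function disturbs a segment with another index. Their sum $\rho$ satisfies $\|\rho\|_{C^2}\le C\delta$, and the broken geodesic has become a closed geodesic of $e^{2\rho}g$.

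The lift of this closed geodesic passes within $CE$ of $K$, and its defect is at most $C\|\rho\|_{C^1}\le CE$. By (H1) it is not contained in $U$ for large $\nu$. Since $\delta$ was arbitrary, the theorem follows.
\end{proof}

\section{Generic metrics and structural stability}\label{sec:generic}

We use the following two results.

\begin{proposition}\cite[Thm.~1.2]{LRR}\label{pro:lrr}
Suppose that all closed geodesics of $e^{2\rho}g$ are hyperbolic for every smooth $\rho$ of sufficiently small $C^2$-norm. Then the closure of the set of periodic orbits of the geodesic flow of $g$ is a hyperbolic set.
\end{proposition}

\begin{proposition}\cite{KT}, \cite[Thm.~C]{Co}\label{pro:co}
There is a $C^4$-dense set of metrics for which the existence of a non-hyperbolic closed geodesic implies the existence of a non-trivial hyperbolic basic set.
\end{proposition}

The second one is a local statement about closed geodesics of twist type. It does not involve the presupposition mentioned after Theorem~\ref{thm:generic}.

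\begin{proof}[Proof of Theorem~\ref{thm:dich} in the Introduction]
Suppose that the conclusion fails. By Proposition~\ref{pro:lrr} the set $\Lambda$ is hyperbolic, and $\Lambda\ne S$ since the flow is not Anosov. Theorem~\ref{thm:closing} gives an arbitrarily small $\rho$ and a closed geodesic $\gamma_1$ of $e^{2\rho}g$ whose lift is not contained in $U$.

All closed geodesics of the metrics $g_s=e^{2s\rho}g$, $0\le s\le1$, are non-degenerate. So $\gamma_1$ extends locally and uniquely to a family $\gamma_s$ of closed geodesics of $g_s$. By the first variation formula their lengths satisfy $|dL/ds|\le L\max|\rho|$. They stay bounded, and by compactness the family extends to $[0,1]$.

The set of $s$ for which the lift of $\gamma_s$ lies in $U$ is closed and contains $0$. If $\rho$ is small, (H1) shows that such a lift lies in the interior of $U$. So the set is open as well and contains $1$, which is a contradiction.
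\end{proof}

\begin{lemma}\label{lem:bott}
Let $g$ have a non-hyperbolic closed geodesic. Arbitrarily close to $g$ there are metrics $g'$ and $g''$ such that

a) every metric $C^2$-close to $g'$ has a non-hyperbolic closed geodesic;

b) an iterate of a prime closed geodesic of $g''$ carries a non-zero periodic normal Jacobi field.
\end{lemma}

\begin{proof}
Let $\gamma$ be prime and non-hyperbolic, of length $L$. Choose a function $\psi\ge0$ which vanishes on $\gamma$ and has positive definite normal Hessian along some arc of $\gamma$. Then $\gamma$ is a geodesic of $e^{2t\psi}g$ for all $t$. Following Bott \cite{Bo}, consider for $|\zeta|=1$ its index form on the complex normal fields with $Y(\cdot+L)=\zeta Y$. The eigenvalues $\mu_j(\zeta,t)$ are continuous. One of them vanishes exactly if $\zeta$ is an eigenvalue of the linearized Poincar\'e map. They increase strictly with $t$, because the form changes by $t\int\mathrm{Hess}\,\psi(Y,\overline Y)$ and eigenfields do not vanish on intervals.

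Choose $j,\zeta_0,\zeta_1$ with $\mu_j(\zeta_0,0)=0\ne\mu_j(\zeta_1,0)$. For small $t\ne0$ of a suitable sign, $\gamma$ is non-degenerate and $\mu_j(\zeta_0,t)\mu_j(\zeta_1,t)<0$. Both properties persist under $C^2$-small perturbations, which gives a).

For small $t>0$ we have $\mu_j(\zeta,-t)<0<\mu_j(\zeta,t)$ at $\zeta=\zeta_0$, hence also at a nearby root of unity. The intermediate value theorem gives b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic} in the Introduction]
The Anosov metrics form a $C^2$-open set, and for them $S$ is a basic set. Let $\mathcal U$ be the $C^2$-interior of the set of metrics with a non-hyperbolic closed geodesic. By Theorem~\ref{thm:dich} and Lemma~\ref{lem:bott}\,a), every metric which is not Anosov lies in the closure of $\mathcal U$. By Proposition~\ref{pro:co} the metrics with a non-trivial hyperbolic basic set are dense in $\mathcal U$. Such a set persists under $C^2$-small perturbations of the metric, and the number of its periodic orbits grows exponentially, cf.~\cite{FH}.
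\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab} in the Introduction]
Anosov flows are structurally stable, cf.~\cite{FH}. Suppose that the flow of $g$ is not Anosov. By the bumpy metrics theorem \cite{An}, every neighborhood of $g$ contains a metric with only countably many closed geodesics. It suffices to find another one with uncountably many.

By Theorem~\ref{thm:dich} and Lemma~\ref{lem:bott}\,b) we may assume that a prime closed geodesic $\gamma$ of length $L$ carries a normal Jacobi field $Y\ne0$ of period $kL$, with $k\ge1$ minimal. Choose a short compact interval $I$ on which $\gamma$ has no multiple points, $Y\ne0$, and $Y(\cdot+jL)\ne Y$ for $0<j<k$. Take a variation of the $k$-th iterate through geodesics with variation field $Y$, and close the curves up by interpolation in the interior of $I$. We obtain a smooth family of closed curves $\gamma_s$. Their curvature vectors $\kappa_s$ are $O(s^2)$ and are supported in a fixed compact subset of the interior of $I$.

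For small $s$ the arcs $\gamma_s|_I$ foliate an embedded surface. Let $\mathbf n$ be their unit normal within it. Define $\rho$ on the surface by $\rho=0$ on $\gamma$ and $d\rho(\mathbf n)=\langle\kappa_s,\mathbf n\rangle$. Extend it linearly in the directions normal to the surface, so that the part of $\nabla\rho$ normal to $\gamma_s$ is $\kappa_s$. Then $\rho$ vanishes near the ends of $I$, and its $2$-jet vanishes along $\gamma$.

Fix a small $a>0$. For $\varepsilon\le s\le(1+a)\varepsilon$ the arcs $\gamma_s|_I$ form a strip. Its distance from the other $k-1$ passages of these curves is at least a fixed multiple of $\varepsilon$. We multiply $\rho$ by a cutoff function at scale $\varepsilon$ which is $1$ near the strip and $0$ near the other passages. The product has $C^2$-norm $O(\varepsilon)$, and all these curves $\gamma_s$ are closed geodesics of the resulting metric.
\end{proof}

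\begin{remark}\rm
Theorem~\ref{thm:closing} does not prescribe where the new closed geodesic lies, and its proof uses the hyperbolicity of $\Lambda$ at the passive vertices. We therefore do not obtain the generic density of closed geodesics in $S$. Nor does the argument apply to the $C^r$-topology with $r>2$, or give a second closed geodesic for every metric.
\end{remark}

\end{document}
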